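\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{%
 \def\rep@title{#2 \ref{##1}}%
 \begin{rep@theorem}}%
 {\end{rep@theorem}}}
\makeatother

\newtheorem{theorem}{Theorem}
\newreptheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\crn}{\operatorname{cr}}
\newcommand{\Alph}{\mathcal{A}}
\newcommand{\Poor}{\mathcal{F}}

\begin{document}
\title[]{On the structure of prime knots and the scarcity of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pattern theorem for the class of all prime knot types: all but exponentially few prime knots with at most $n$ crossings contain linearly many disjoint essential copies of any given prime tangle. It follows that not only alternating knots, but all hyperbolic knots, are exponentially rare. In fact almost every prime knot is a satellite of any prescribed nontrivial knot, as Belousov and Malyutin conjectured. We also show that the number of prime knots with at most $n$ crossings has an exponential growth rate, and that the genus, unknotting number, bridge number and simplicial volume of a typical prime knot are of order $n$.
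\end{abstract}

\maketitle

Sundberg and Thistlethwaite~\cite{ST} computed the growth rate of the number of prime alternating links, and Thistlethwaite~\cite{Th} showed that these are exponentially rare among prime links. Chapman~\cite{Ch18} obtained the corresponding rarity theorem for knots. In place of an exact enumeration he used a pattern theorem, which says that a typical prime alternating knot contains linearly many copies of a given alternating tangle. His argument depends on the flyping theorem of Menasco and Thistlethwaite~\cite{MT}, which has no known counterpart for general knots.

A prime alternating knot is either hyperbolic or a torus knot~\cite{Men}, so one can ask whether the much larger class of hyperbolic knots is rare as well. The tables suggest the opposite: of the roughly 1.7 million prime knots with up to 16 crossings, only 32 are not hyperbolic~\cite{HTW}. It was conjectured that the proportion of hyperbolic knots among prime knots with at most $n$ crossings tends to~1~\cite[p.~119]{Ad}. Malyutin showed that this conflicts with additivity of the crossing number~\cite{Mal16}, and that the analogue for links is false~\cite{Mal19}. Belousov and Malyutin~\cite{BM} then disproved the conjecture. They showed that the proportion of satellites has upper limit greater than $1/(2\cdot10^{17})$, and that the proportion of satellites of any fixed nontrivial knot has positive upper limit. They conjectured that the latter proportion tends to~1. We prove this, with an exponential rate.

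\begin{theorem}\label{thm:rare}
Let $J$ be a nontrivial knot. All but exponentially few prime knot types are satellites of $J$. In particular, hyperbolic knots, alternating knots and almost alternating knots are exponentially rare among prime knots.
\end{theorem}

Throughout, $P_n$ is the number of prime knot types with at most $n$ crossings. A property holds for \emph{all but exponentially few} prime knot types if there is $d<1$ such that, for all large $n$, it fails for at most $d^nP_n$ of these types.

Pattern theorems go back to Kesten's work on self-avoiding walks~\cite{Ke}. They are known for planar maps~\cite{BGR}, for knot diagrams~\cite{Ch17} and for alternating knot types~\cite{Ch18}. Theorem~\ref{thm:rare} follows from one that holds for all prime knot types.

\begin{theorem}\label{thm:pattern}
Let $R$ be a prime tangle. There is $c>0$ such that all but exponentially few prime knot types with at most $n$ crossings contain at least $cn$ disjoint essential copies of $R$.
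\end{theorem}

Primeness of $R$ is necessary, because a rational tangle is never essential and a prime knot cannot contain two disjoint local knots. The proof needs a growth rate for $P_n$. Its upper and lower growth rates are known to lie between $2$ and $10.4$~\cite{ES,We,Sto}, but whether they agree was left open in~\cite{Ch18}; see also the discussion of the counting problem in~\cite{La}.

\begin{theorem}\label{thm:growth}
The limit $\mu=\lim_{n\to\infty}P_n^{1/n}$ exists.
\end{theorem}

The usual proof of a pattern theorem inserts the pattern in many places and counts the results. For knot types the difficulty is to know that different places give different knots. We cut a minimal diagram into tiles of bounded size with short boundaries, and surround some of the tiles by rings of patterns. The new knot remembers the tangle inside each ring, and also the order in which the knot visits the rings. If the tiles are sufficiently varied, this produces too many new knots. If they are not, the original knot has a short description, and there are few such knots.

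Several ingredients are borrowed. The insertion count is that of~\cite{Ke,BGR,Ch17}, and the use of a shield around the pattern comes from~\cite{Ch18}. Malyutin~\cite{Mal16} introduced the insertion of satellite tangles into arbitrary minimal diagrams, in a count that needs only upper bounds on crossing numbers. Our dead disks are modeled on the soluble crossings of~\cite{BM}.

We count knots with \emph{at most} $n$ crossings, as in~\cite{Ad,BM}. For knots with \emph{exactly} $n$ crossings, we obtain the same conclusions along a set of $n$ with gaps $O(\log n)$, but not for every $n$. This is explained after the applications, in Section~\ref{sec:exact}.

\section{Definitions}\label{sec:definitions}

We work in the piecewise linear category. A \emph{knot type} is an unoriented knot in $S^3$, up to orientation-preserving homeomorphism, and $\crn(K)$ is its crossing number. A \emph{trivial ball} for $K$ is a ball that meets $K$ in one unknotted arc. A nontrivial knot is \emph{prime} if every sphere meeting it transversely in two points bounds a trivial ball. We write $\Sigma(\cdot)$ for the double branched cover.

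A \emph{tangle} is a ball with two disjoint properly embedded arcs, its \emph{strings}. A \emph{local knot} is a ball that meets the strings in one knotted arc. A tangle is \emph{prime} if it has no local knots and its four-punctured boundary is incompressible in the complement of the strings. A tangle without local knots that is not prime is \emph{rational}. We use the following results of Lickorish~\cite{Li}. A tangle $T$ is prime if and only if $\Sigma(T)$ is irreducible with incompressible boundary. A tangle sum of two prime tangles is prime. A knot that is the union of two prime tangles is prime.

A \emph{Conway sphere} for $K$ meets $K$ transversely in four points. It is \emph{essential} if, with these points removed, it is incompressible in $S^3\setminus K$. A \emph{copy} of a tangle $T$ in $K$ is a ball $B$ such that $(B,B\cap K)$ is homeomorphic to $T$, preserving orientation. The copy is \emph{essential} if $\partial B$ is.

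We need three particular objects.

The tangle $R_0$ is the horizontal sum of two vertical twists of three crossings each, one of either sign. Krebes~\cite{Kr} showed that it cannot occur in the unknot. It is prime, since $\Sigma(R_0)$ is Seifert fibered over a disk with two exceptional fibers. Its strings run from left to right, so adding it to another tangle creates no closed component.

The \emph{shield} $H$ is the quotient of the exterior of the Whitehead link by a strong inversion. It is $S^2\times I$ with four arcs, the images of the axis, and has four endpoints on each boundary sphere. Its double branched cover is the Whitehead link exterior, and with cone angle $\pi$ along the arcs it is a hyperbolic orbifold of finite volume. Copies of $H$ are defined as for tangles, and are essential if both boundary spheres are. The axis visits both link components, so at least two of the arcs join the two boundary spheres. Thus each sphere contains both ends of at most one arc. Any tangle $T$ can therefore be glued to a boundary sphere of $H$, after adding at most one crossing, without creating a closed component. If $T$ is prime then so is the resulting tangle, by Lickorish's criterion.

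Given a prime tangle $R$, the \emph{marker} $X$ is the prime tangle obtained by gluing $H$ to the sum $R+R_0$ in this way.

\begin{lemma}\label{lem:persist}
\leavevmode
\begin{enumerate}
\item If a knot contains $k$ disjoint copies of $R_0$, its space of Fox $3$-colorings has dimension at least $k+1$. In particular the unknot contains no copy of $R_0$.
\item If a prime knot $K$ contains two disjoint copies of $X$, then every copy of $X$ that is disjoint from another is essential. The copy of $R$ inside it is also essential, and $\Sigma(R)$ is $\pi_1$-injective in $\Sigma(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a $3$-coloring of a vertical twist of three crossings, the two top colors are arbitrary and the bottom colors repeat them. So $R_0$ has a coloring that is $0$ on its four ends and $1$ on the two arcs between the twists. By shrinking the $k$ balls we get a diagram that displays all the copies in this form. The $k$ colorings extend by zero, and together with a constant coloring they are linearly independent.

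(2) Let $T$ be the tangle complementary to the given copy. If $T$ had a local knot, the complement of that local knot would be a trivial ball containing $R_0$, contrary to (1). Since $T$ contains $R_0$ and rational tangles occur in the unknot, $T$ is not rational. So $T$ is prime. Now $\Sigma(K)$ is obtained from $\Sigma(R)$ by attaching $\Sigma(R_0)$ along an annulus, then $\Sigma(H)$ along a torus, and then $\Sigma(T)$ along a torus. Each of these surfaces is $\pi_1$-injective on both sides. The claims follow from van Kampen's theorem.
\end{proof}

If $K$ is prime, the orbifold $(S^3,K)$ with cone angle $\pi$ is irreducible. By Bonahon and Siebenmann~\cite{BS}, it has a minimal system of disjoint incompressible tori and Conway spheres that cuts it into Seifert fibered and atoroidal orbifolds, and this system is unique up to isotopy. We call these orbifolds the \emph{characteristic parts}. They allow us to recognize shields and markers. We also use that simplicial volume is additive under cutting along incompressible tori~\cite{So}.

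\begin{lemma}\label{lem:recognize}
Let $K$ be a prime knot.
\begin{enumerate}
\item There is a family of $O(\crn(K))$ disjoint copies of $H$ such that every family of disjoint essential copies of $H$ is carried to a subfamily of it by an isotopy of $(S^3,K)$.
\item If $K$ contains three disjoint essential copies of $X$, then the same statement holds for $X$.
\item The self-homeomorphisms of $H$, and those of $X$, restrict to only finitely many isotopy classes of homeomorphisms of the punctured boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given disjoint essential copies of $H$, cut along their boundaries, and then along the characteristic systems of the complementary orbifolds. All the resulting parts are Seifert fibered or atoroidal. Now discard redundant surfaces. As $H$ is hyperbolic, a boundary sphere of a copy is redundant only when it is parallel to another surface of the system. By uniqueness, the copies are isotopic to distinct characteristic parts. So we may take for our family all characteristic parts homeomorphic to $H$, shrunk slightly. Each contributes the same positive amount to the simplicial volume of $\Sigma(K)$. That volume is $O(\crn(K))$, since a diagram of $K$ gives a triangulation of $\Sigma(K)$ with linearly many tetrahedra.

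(2) Take all copies of $X$ that consist of a member of the family in (1), as outer shield, together with one of its two complementary balls. By (1), disjoint essential copies of $X$ can be isotoped to copies of this form. It remains to see that two distinct copies of this form are disjoint. Their boundaries are disjoint, so otherwise they are nested or cover $S^3$. Let $v>0$ be the simplicial volume of $\Sigma(X)$. If they were nested, the outer shield of the larger copy would lie outside the smaller, giving $v>v$. If they covered $S^3$, then $\Sigma(K)$ would have volume at most $2v$, whereas it has volume at least $3v$.

(3) A self-homeomorphism lifts to the double cover. Up to isotopy, the lift preserves the JSJ piece next to the boundary, which is the Whitehead link exterior. By Mostow rigidity it has only finitely many possible actions on the homology of the boundary tori. A mapping class of a four-punctured sphere is determined, up to finitely many choices, by its action on the homology of the covering torus.
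\end{proof}

\section{Results}\label{sec:results}

\subsection{The growth rate of prime knot types}\label{sec:growth}

\begin{reptheorem}{thm:growth}
The limit $\mu=\lim_{n\to\infty}P_n^{1/n}$ exists, and $2\le\mu<\infty$.
\end{reptheorem}

\begin{proof}
Let $Q_n$ count the prime knot types with at most $n$ crossings that are not two-bridge. Belousov and Malyutin proved that every diagram of a prime knot has a crossing whose complementary tangle has no local knots \cite[Lemma~1 and the proof of Corollary~1]{BM}. For each $K$ counted by $Q_n$, choose such a tangle $T_K$ in a minimal diagram. It is not rational, because $K$ is not two-bridge. So it is prime.

Given $K_1$ and $K_2$ counted by $Q_m$ and $Q_n$, glue $T_{K_1}$ and $T_{K_2}$ to the two sides of a fixed annular diagram of $H$. Adding at most one crossing on each side makes the result a knot $K$. It is a union of two prime tangles, hence prime, and the copy of $H$ is essential. It is not two-bridge, since $\Sigma(K)$ contains an incompressible torus. It has at most $m+n+\kappa_0$ crossings, for a constant $\kappa_0$.

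By Lemma~\ref{lem:recognize}, $K$ determines the copy of $H$ up to $O(m+n)$ choices, and the identification of its boundary with $\partial H$ up to $O(1)$ choices. These data and the added crossings determine $K_1$ and $K_2$. So there is a constant $\kappa_1\ge1$ with
\begin{equation}\label{eq:supermult}
Q_{m+n+\kappa_0}\ \ge\ \frac{Q_mQ_n}{\kappa_1(m+n)}.
\end{equation}

Put $f(n)=\log Q_{n-\kappa_0}$. For large $m$ and $n$ we have
\[
f(m+n)\ge f(m)+f(n)-\log\bigl(\kappa_1(m+n)\bigr).
\]
Repeated doubling gives $f(2^jm)\ge2^j\bigl(f(m)-\log(4\kappa_1m)\bigr)$. Writing $k$ in binary, we get
\[
f(km)\ge k\bigl(f(m)-\log(4\kappa_1m)\bigr)-\log_2k\cdot\log(\kappa_1km).
\]
Since $f$ is nondecreasing, $\liminf f(n)/n\ge\bigl(f(m)-\log(4\kappa_1m)\bigr)/m$ for every large $m$. Thus $Q_n^{1/n}$ converges, and its limit is finite by~\cite{We}. The number $P_n-Q_n$ of two-bridge knots has growth rate $2$~\cite{ES}. So $P_n^{1/n}$ converges to the larger of these two rates.
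\end{proof}

\subsection{Patterns in prime knot types}\label{sec:patterns}

\begin{reptheorem}{thm:pattern}
Let $R$ be a prime tangle. There are $c>0$ and $d<1$ such that, for all large $n$, at most $d^nP_n$ prime knot types with at most $n$ crossings fail to contain $cn$ disjoint essential copies of $R$.
\end{reptheorem}

We first attach a word to each prime knot type, and show that few knots have monotonous words. We then describe the insertion of rings, and finally we count.

For each prime knot type, fix a minimal diagram $D\subset S^2$, and a representative $K$ that lies in $S^2$ except for small overpasses. All further choices are also made once for each type. Let $C\subset S^2$ be a circle that is transverse to $D$ and avoids the crossings. Cap it off with a disk on either side of $S^2$ to get a sphere $S_C$, which meets $K$ only on $C$. Disjoint circles are given disjoint spheres. If $F\subset S^2$ is a subsurface bounded by such circles, let $\widehat F\subset S^3$ be the region bounded by their spheres with $\widehat F\cap S^2=F$.

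A disk $U\subset S^2$ is \emph{dead} if the ball $\widehat U$ lies in the interior of a trivial ball for $K$. A circle is \emph{live} if neither of the disks it bounds is dead. We will use three facts.
\begin{enumerate}
\item[(D1)] The Wirtinger generators of all arcs that meet a dead disk are equal in the knot group. Indeed, after a common conjugation they are meridians in the complement of an unknotted arc in a ball, whose group is cyclic.
\item[(D2)] Two dead disks cannot cover $S^2$. Otherwise the knot group would be cyclic, by (D1) and the connectedness of $D$.
\item[(D3)] A live circle that meets $D$ does so in at least four points. The number is even, and if it were two then $S_C$ would bound a trivial ball.
\end{enumerate}

Fix positive integers $\rho$ and $L$, and suppose that $\rho+L<\crn(K)\le n$. By the theorem of Lipton and Tarjan~\cite{LT}, a planar graph with at most $n$ vertices has a set of $O(n/\sqrt\rho)$ vertices whose removal leaves components with at most $\rho$ vertices. Apply this to $D$, and cut every edge incident to the chosen vertices. For each component of the cut graph, take a thin regular neighborhood in $S^2$ and add those complementary disks that miss $D$. We call the resulting planar surfaces \emph{pieces}. The closed complementary disks of a piece are its \emph{holes}, and the points of $D$ on its boundary are its \emph{endpoints}.

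The pieces are disjoint and contain all the crossings. Each has at most $\rho$ crossings and at most $4\rho$ endpoints, and each of its boundary circles meets $D$. The total number of endpoints is at most
\[
b_*=\beta n/\sqrt\rho,
\]
where $\beta$ is an absolute constant.

From now on, the dead disks we consider are those bounded by boundary circles of pieces. By (D2), the maximal ones are pairwise disjoint. A piece \emph{survives} if it lies in no dead disk. A dead hole of a surviving piece is a maximal dead disk. A surviving piece is \emph{exceptional} if its dead holes contain more than $L$ crossings in total, so there are at most $n/L$ exceptional pieces. A \emph{tile} is the union of a surviving piece that is not exceptional with all its dead holes. The tiles are disjoint, and each has at most $\rho+L$ crossings. The boundary of a tile is therefore nonempty, and it consists of live circles.

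Choose a direction on $K$ and a base point outside the pieces. Number the endpoints on the boundary of each tile $F$ in the order in which $K$ meets them. The \emph{type} of $F$ is the pair $(\widehat F,K\cap\widehat F)$, with this numbering and with the circles $\partial F$ oriented as the boundary of $F$, up to orientation-preserving homeomorphism. Since $D\cap F$ is connected and of bounded size, the types belong to a finite alphabet $\Alph$ that depends only on $\rho$ and $L$. Let $b(a)$ be the number of endpoints of the type $a$. Order the tiles by their first endpoints along $K$. Their types then spell a word $w(K)$ of length at most $n$.

Fix $z\in(0,1)$ and a positive integer $\ell$. Divide $w(K)$ into consecutive blocks of $\ell$ letters, the last possibly shorter. A block is \emph{rich} if
\begin{equation}\label{eq:rich}
\sum_a z^{b(a)}\ge2,
\end{equation}
where the sum is over the \emph{distinct} letters in the block.

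\begin{lemma}\label{lem:few}
For every $z\in(0,1)$ there are $\rho$, $L$, $\ell$ and $\gamma>0$ with the following property. The number of prime knot types $K$ such that $\rho+L<\crn(K)\le n$ and $w(K)$ has fewer than $\gamma n$ rich blocks is $O((3/2)^n)$.
\end{lemma}

\begin{proof}
The \emph{skeleton} of $K$ consists of the following data, up to orientation-preserving homeomorphism of $S^2$:
\begin{itemize}
\item the pieces, the arcs of $D$ outside them, the base point and the direction;
\item the way in which $D$ pairs the endpoints within each piece;
\item which disks are dead, and which pieces are exceptional.
\end{itemize}
The skeleton determines the tiles, their order, the numbering of their endpoints, and the direction of every arc outside the pieces.

We claim that the skeleton, the diagrams in the exceptional pieces, and the word together determine the knot group. Suppose that $K$ and $K^*$ share these data. We may assume that their skeleta coincide, along with the spheres $S_C$ and the diagrams in the exceptional pieces. For each tile $F$, equality of types gives a homeomorphism of $\widehat F$ taking $K\cap\widehat F$ to $K^*\cap\widehat F$. It fixes every endpoint, and it preserves each boundary sphere and its equator together with their orientations. After an isotopy it is therefore the identity on $\partial\widehat F$. These maps extend by the identity to a homeomorphism $h$ of $S^3$.

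The diagrams of $h(K)$ and $K^*$ now agree outside the maximal dead disks that are not contained in tiles. Each such disk $U$ is dead for $K^*$. It is also dead for $h(K)$, since $h$ is the identity on $\widehat U$. By (D1), the groups of both knots have the following presentation. The generators are the arcs outside these disks. The relations are those of the crossings outside the disks, together with the equality of any two arcs that end on the same disk. This proves the claim. A prime knot is determined by its group up to mirror image~\cite{Wh,GL}, so at most two knot types share the same data.

It remains to count the data. Suppose there are $b\le b_*$ endpoints. In each piece, contract a spanning tree of the diagram and delete the other uncut edges. This gives a connected planar map with $b/2$ edges, rooted at the base point, and there are at most $2\cdot12^{b/2}$ such maps~\cite{Tu}. For each endpoint, record its successor on its boundary circle and its partner in its piece. This can be done in at most $(4\rho)^{2b}$ ways. It determines the pieces and the arcs between them, because the complementary regions of their union are disks. There are at most $6^b$ ways to specify the dead disks and the exceptional pieces. Summing over $b$, there are at most $4(20\rho)^{2b_*}$ skeleta.

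Up to homeomorphisms fixing its boundary, a given piece has at most $\alpha$ possible diagrams, where $\alpha\ge1$ depends only on $\rho$. So there are at most $\alpha^{n/L}$ choices for the exceptional diagrams.

Given the skeleton, we specify the word as follows. First choose the set of letters in each block, in at most $2^{|\Alph|(n/\ell+1)}$ ways. This determines which blocks are rich. Write out the rich blocks in full, in at most $|\Alph|^{\ell\gamma n}$ ways. In any other block \eqref{eq:rich} fails, so fewer than $2z^{-k}$ of its letters have $k$ endpoints. The skeleton gives the number of endpoints at every position of the word. Hence the remaining letters can be chosen in at most $(2/z)^{b_*}$ ways.

Altogether, the number of knot types is at most a constant times
\[
\Bigl[\bigl(800\rho^2/z\bigr)^{\beta/\sqrt\rho}\cdot\alpha^{1/L}\cdot2^{|\Alph|/\ell}\cdot|\Alph|^{\ell\gamma}\Bigr]^n.
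\]
Choose $\rho$, $L$, $\ell$ and $\gamma$, in this order, so that each of the four factors is at most $1.1$. As $1.1^4<3/2$, the lemma follows.
\end{proof}

We now describe the insertion. Let $\sigma$ be a nonempty set of tiles of $K$, with $b(\sigma)$ endpoints in all. For each boundary circle $C$ of a tile in $\sigma$, draw a parallel circle $C'$ just outside the tile. The thin annulus $A_C$ between them meets $D$ in spanning arcs and avoids the base point. Let
\[
\Gamma=K\cup\bigcup_C(C\cup C').
\]
This is a connected $4$-valent spatial graph with $2b(\sigma)$ vertices, which are the points where the circles meet $K$. The \emph{ring} $\Pi_C=\Gamma\cap A_C$ is a prism over a cycle, and by (D3) the cycle has length at least four. In particular $\Pi_C$ is a $3$-connected plane graph.

Surround each vertex $v$ by a small ball $B_v$, and let $M$ be the complement of their interiors. Identify $B_v$ with a standard ball, preserving orientation, so that the equatorial disk is $B_v\cap S^2$ with its orientation and the southern edge points toward the tile. The eastern and western edges then run along the circle.

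Fix a diagram of the marker $X$, with $\chi$ crossings, whose strings join north to east and south to west. Insert it into $B_v$ at each vertex on a circle $C'$. At each vertex on a circle $C$, insert it rotated by a quarter turn, so that north is joined to west and south to east. Call the result $K_\sigma$.

Suppose that we instead insert crossingless tangles with the same pairings. A strand arriving from the north then goes one step east along $C'$, crosses $A_C$, goes one step west along $C$, and leaves to the south. These paths use each edge of the ring exactly once, and straightening them gives back $K$. We draw two conclusions. First, $K_\sigma$ is a knot, and
\begin{equation}\label{eq:cost}
\crn(K_\sigma)\le\crn(K)+2\chi\,b(\sigma).
\end{equation}
Second, disjoint copies of $X$ in $K_\sigma$ that lie in $M$ give equally many disjoint copies of $X$ in $K$.

\begin{lemma}\label{lem:prime}
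The knot $K_\sigma$ is prime, and the inserted copies of $X$ are essential.
\end{lemma}

\begin{proof}
Since $\Gamma$ is connected, $M\setminus\Gamma$ is irreducible. Since all its degrees are even, $\Gamma$ has no bridge, and a sphere transverse to its edges meets it in an even number of points. We check two further properties of $M$.

\emph{Each $\partial B_v\setminus\Gamma$ is incompressible in $M\setminus\Gamma$.} A compressing disk would extend to a sphere that meets $\Gamma$ only at $v$ and separates $\Gamma\setminus\{v\}$. But three of the four edges at $v$ are joined through the ring with $v$ removed, and the fourth is not a bridge. So $\Gamma\setminus\{v\}$ is connected.

\emph{Each sphere $S\subset M$ that meets $\Gamma$ in two points bounds a ball in $M$ that meets $\Gamma$ in an unknotted arc.} The rings are $3$-edge-connected, so all vertices of any one ring lie on the same side of $S$. Suppose first that $S$ meets an edge $e$ of a ring. Then both points lie on $e$, and one side of $S$ meets $\Gamma$ only in a subarc of $e$. This arc is unknotted, because $e$ lies on an unknotted cycle, namely the boundary of a quadrilateral of $A_C$.

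Suppose now that $S$ misses the rings. Consider the quadrilaterals of all the annuli $A_C$ and the hemispheres of all the spheres $S_C$. These are disks with boundaries in the rings, and their interiors miss $\Gamma$ and one another. Take a circle of intersection with $S$ that is innermost on one of these disks. By parity it does not separate the two points of $S\cap\Gamma$ on $S$, so by irreducibility an isotopy of $S$ removes it. We may thus assume that $S$ misses each of the connected sets
\[
Z_C=A_C\cup S_C\cup\bigcup_{v\in\Pi_C}B_v.
\]
As $K$ is prime, $S$ bounds a trivial ball for $K$. This ball contains no $S_C$, because $C$ is live. So it misses every $Z_C$, and it is the required ball.

The prime tangle $X$ has the same two properties. Hence the spheres $\partial B_v$ are essential for $K_\sigma$, and primeness follows by the argument of~\cite{Li}, which we recall. Let $S$ be a sphere meeting $K_\sigma$ in two points, isotoped to meet $\partial M$ in as few circles as possible. If there are any, then some innermost disk of $S$ has at most one puncture. By incompressibility or by parity, its boundary bounds a disk in $\partial M$ with the same number of punctures. The two disks together bound a ball that is trivial or misses the knot, and an isotopy across this ball removes the circle. So $S$ misses $\partial M$, and therefore bounds a trivial ball. Finally, $K_\sigma$ is nontrivial by Lemma~\ref{lem:persist}.
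\end{proof}

The next lemma says that the rings remember what they enclose.

\begin{lemma}\label{lem:recover}
Let $\Gamma$ and $\Gamma^*$ be constructed from $(K,\sigma)$ and $(K^*,\sigma^*)$. Let $f$ be an orientation-preserving homeomorphism of $S^3$ with $f(\Gamma)=\Gamma^*$. Suppose that
\begin{enumerate}
\item $f$ maps vertex balls to vertex balls, respecting the standard identifications;
\item $f$ preserves the distinction between vertices on circles $C$ and on circles $C'$;
\item $f$ maps the directed edge containing the base point of $K$ to the one containing the base point of $K^*$.
\end{enumerate}
Then $f(K)=K^*$, and the tiles of $\sigma$ and of $\sigma^*$ have the same sequence of types.
\end{lemma}

\begin{proof}
The knot $K$ is the union of the edges that leave vertices to the north or south, and the circles are formed by the other edges. So $f(K)=K^*$, and $f$ preserves the order in which the knot meets the vertices. Also $f$ takes each oriented circle $C$ to an oriented circle $C^*$ of the same kind, and the ring $\Pi_C$ to $\Pi_{C^*}$.

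Let $Y$ and $Y^*$ be regular neighborhoods in $S^2$ of these two rings. The oriented ribbons $f(Y)$ and $Y^*$ have the same core graph, and agree in the vertex balls. Up to isotopy they differ by some number $t_e$ of full twists along each edge $e$. Both ribbons induce the zero framing on every cycle of the ring, so the $t_e$ sum to zero over every cycle. Each edge $e$ is the intersection of two faces of the prism. Adding the equations for these two faces and subtracting the equation for their union gives $2t_e=0$.

After an isotopy that preserves $\Gamma^*$, we may therefore assume that $f$ matches the ribbons, and maps the exterior of $\Gamma$ to the exterior of $\Gamma^*$. In this exterior, the images of the hemispheres of the $S_C$ and the hemispheres of the $S_{C^*}$ are two systems of disjoint disks with the same boundaries. The exterior is irreducible, so the two systems are isotopic relative to their boundaries. Thus we may assume that $f(S_C)=S_{C^*}$ for every $C$.

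For $F\in\sigma$, the region $\widehat F$ is the closure of a component of the complement of these spheres. It is the one into which the southern edges at $\partial F$ point. Hence $f(\widehat F)=\widehat{F^*}$ for some $F^*\in\sigma^*$. The map preserves the strings, the oriented boundary circles, the numbering of the endpoints, and the order of the tiles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
Let $X$ be the marker made from $R$. Let $g$ be the number of isotopy classes of boundary maps of $X$ in Lemma~\ref{lem:recognize}(3), and put
\[
z=\frac{1}{2\,(8g)^2(\mu+1)^{2\chi}}.
\]
Take $\rho$, $L$, $\ell$ and $\gamma$ from Lemma~\ref{lem:few}, and put $c=\gamma/2$. Let $\Poor_n$ be the set of prime knot types with at most $n$ crossings that contain at most $cn$ disjoint copies of $X$, essential or not. Let $\Poor_n'$ consist of those $K\in\Poor_n$ with $\crn(K)>\rho+L$ whose words have at least $\gamma n$ rich blocks. Then $|\Poor_n\setminus\Poor'_n|=O((3/2)^n)$.

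For $K\in\Poor_n'$, consider the first $\lceil\gamma n\rceil$ rich blocks of $w(K)$. A \emph{selection} $\sigma$ is formed by choosing a letter that occurs in each of these blocks, and taking the first tile of the block that has this type. Different selections for $K$ have different sequences of types. By \eqref{eq:rich},
\begin{equation}\label{eq:out}
\sum_{\sigma}z^{b(\sigma)}\ge2^{\gamma n}.
\end{equation}

Fix an integer $b\ge4$ and a knot $K'$. We claim that at most
\begin{equation}\label{eq:in}
2^{cn}(8g)^{2b}
\end{equation}
pairs $(K,\sigma)$, with $K\in\Poor_n'$ and $\sigma$ a selection, have $b(\sigma)=b$ and $K_\sigma$ equivalent to $K'$.

Suppose that there is such a pair. By Lemma~\ref{lem:prime}, $K'$ is prime and contains $2b\ge8$ disjoint essential copies of $X$. Let $X_1,\dots,X_k$ be the family given by Lemma~\ref{lem:recognize}(2). For each pair, choose an equivalence from $K_\sigma$ to $K'$ that takes the inserted copies onto members of this family. The other members then correspond to disjoint copies in $M$, and hence in $K$. So $k\le2b+cn$. Record the following:
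\begin{itemize}
\item which of the $X_i$ were inserted, with at most $2^{2b+cn}$ choices;
\item for each of these, the isotopy class of the resulting identification of $\partial X_i$ with $\partial X$, with at most $g^{2b}$ choices in all;
\item for each of these, whether it lies on a circle $C$ or $C'$, with at most $2^{2b}$ choices in all;
\item the directed arc between inserted copies that contains the base point, with at most $8b\le2^{2b}$ choices.
\end{itemize}
The number of records is at most \eqref{eq:in}. If $(K,\sigma)$ and $(K^*,\sigma^*)$ have the same record, then we obtain a homeomorphism from $M$ to $M^*$ that matches the graphs. After an isotopy it respects the standard identifications on the spheres $\partial B_v$. It then extends over the balls $B_v$ to a map $f$ as in Lemma~\ref{lem:recover}. So $K$ and $K^*$ are the same knot type, and therefore have the same chosen diagram and word. The two selections have the same sequence of types, so they are equal. This proves the claim.

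Let $\mu<\lambda\le\mu+1$, and choose $A$ so that $P_m\le A\lambda^m$ for all $m$. Sum \eqref{eq:out} over $\Poor'_n$ and group the terms by $b(\sigma)$ and $K_\sigma$. By Lemma~\ref{lem:prime}, \eqref{eq:cost} and \eqref{eq:in},
\[
2^{\gamma n}|\Poor_n'|\le\sum_{b\ge4}z^b\,2^{cn}(8g)^{2b}P_{n+2\chi b}
\le A\,2^{cn}\lambda^n\sum_{b\ge4}2^{-b}\le A\,2^{cn}\lambda^n.
\]
Letting $\lambda$ decrease to $\mu$, and using $\mu\ge2$, we find that
\[
\limsup_{n\to\infty}|\Poor_n|^{1/n}\le\max\{3/2,\;2^{-\gamma/2}\mu\}<\mu.
\]
By Theorem~\ref{thm:growth} there is $d<1$ with $|\Poor_n|\le d^nP_n$ for all large $n$. Every other prime knot with at most $n$ crossings contains more than $cn$ disjoint copies of $X$. Once $cn\ge1$, Lemma~\ref{lem:persist}(2) shows that each of them contains an essential copy of $R$.
\end{proof}

\subsection{The rarity of hyperbolic knot types}\label{sec:rarity}

\begin{reptheorem}{thm:rare}
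Let $J$ be a nontrivial knot. There is $c>0$ such that all but exponentially few prime knot types $K$ with at most $n$ crossings have $cn$ disjoint copies of the exterior of $J$ in their complement, each bounded by an essential torus. In particular they are satellites of $J$, and they are not hyperbolic, alternating or almost alternating.
\end{reptheorem}

\begin{proof}
Let $R_J$ be the tangle formed by two parallel strings that run through a tube knotted like $J$. The rest of the ball is the exterior $E(J)$. The tube encloses two strings, so $E(J)$ lifts to two copies of itself in $\Sigma(R_J)$, while the tube lifts to a product joining them. Thus $\Sigma(R_J)$ consists of two copies of $E(J)$ glued along meridional annuli. It is irreducible with incompressible boundary, so $R_J$ is prime. Moreover each copy of $E(J)$ is $\pi_1$-injective in it.

Apply Theorem~\ref{thm:pattern} to $R_J$. The copies produced in its proof have $\Sigma(R_J)$ $\pi_1$-injective in $\Sigma(K)$, by Lemma~\ref{lem:persist}(2). So each torus $\partial E(J)$, pushed slightly into $E(J)$, lifts to a $\pi_1$-injective torus in $\Sigma(K)$. It is therefore incompressible in $S^3\setminus K$. It is not boundary parallel, since a meridian of $K$ does not lift to a loop. On its other side it bounds a solid torus that contains $K$ and has core $J$. Hence $K$ is a satellite of $J$.

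Satellite knots are not hyperbolic, and prime alternating and prime almost alternating knots are not satellites~\cite{Men,AA}.
\end{proof}

Hyperbolic knots are prime, so they are also exponentially rare among all knots with at most $n$ crossings. The same holds for alternating knots, prime or composite. Indeed, the summands of an alternating knot are alternating~\cite{Men} and their crossing numbers add~\cite{Mu}, so including composites does not raise the growth rate of alternating knots.

\subsection{Invariants of typical prime knot types}\label{sec:invariants}

Each of the invariants below is $O(\crn(K))$ for every knot. The pattern theorem shows that this is their typical order.

\begin{theorem}\label{thm:invariants}
There is $c>0$ such that all but exponentially few prime knot types with at most $n$ crossings have genus, unknotting number, bridge number and simplicial volume all at least $cn$.
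\end{theorem}

\begin{proof}
By Theorem~\ref{thm:pattern}, we may assume that $K$ contains $k$ disjoint copies of $R_0$, where $k$ is linear in $n$. By Lemma~\ref{lem:persist}(1), its space of $3$-colorings has dimension at least $k+1$, so $H_1(\Sigma(K);\mathbb F_3)$ has dimension at least $k$. The first dimension is at most the bridge number, since a coloring is determined by its values on the bridges. The second is at most twice the genus, as one sees from a Seifert matrix. It is also at most the unknotting number, by Wendt's inequality~\cite{Wen}. Finally, take $J$ to be the figure-eight knot in Theorem~\ref{thm:rare}. Each copy of $E(J)$ adds a fixed positive amount to the simplicial volume of the exterior of $K$.
\end{proof}

\subsection{Knots of exact crossing number}\label{sec:exact}

Let $p_m=P_m-P_{m-1}$, and let $\mathcal N$ be the set of $m$ with $p_m\ge P_m/m$. For $m\in\mathcal N$, an exceptional set of size $d^mP_m$ is at most a fraction $md^m$ of the prime knots with exactly $m$ crossings. So Theorems~\ref{thm:rare}, \ref{thm:pattern} and~\ref{thm:invariants} hold for knots with exactly $m$ crossings as $m\to\infty$ in $\mathcal N$. Also $p_m^{1/m}\to\mu$ along $\mathcal N$.

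\begin{proposition}\label{prop:window}
There is a constant $\kappa$ such that, for all large $n$, at least half of the prime knot types with at most $n$ crossings have more than $n-\kappa\log n$ crossings. Consequently $\mathcal N$ meets the interval $[n-\kappa\log n,\,n]$.
\end{proposition}

\begin{proof}
Two-bridge knots have no essential Conway spheres, so Theorem~\ref{thm:pattern} gives $Q_n\ge P_n/2$ for large $n$. Since $\mu\ge2$, we can choose $k=O(\log n)$ with $Q_k\ge4\kappa_1n$. By \eqref{eq:supermult},
\[
P_n\ge Q_n\ge4Q_{n-k-\kappa_0}\ge2P_{n-k-\kappa_0}.
\]
This is the first statement. It follows that some $m$ in the interval has $p_m\ge P_n/(2\kappa\log n+2)$, which is at least $P_m/m$ when $n$ is large.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The proof uses no description of minimal diagrams and no lower bound on the crossing number of the knots it constructs. This is why it applies to all prime knots. The constants it produces are extremely small, so there is no conflict with the predominance of hyperbolic knots in the tables.

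The same feature limits what we can prove. We have not shown that $\mathcal N$ contains every large integer, nor that $p_n^{1/n}$ converges. Both would follow if $p_n$ were nondecreasing, as it is throughout the tables. Our copies of $R$ are also topological. Unlike those of~\cite{Ch18}, they are not known to be visible in a minimal diagram. It would be interesting to know whether they usually are, and to have any estimate of the crossing number at which satellites overtake hyperbolic knots.

\end{document}
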